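\documentclass[letterpaper,12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\def\Br{{\rm Br}}
\def\Gal{{\rm Gal}}
\def\Hom{{\rm Hom}}
\def\inv{{\rm inv}}
\def\ab{{\rm ab}}
\def\AA{{\mathbf A}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\G{{\mathbb G}}
\def\O{{\cal O}}
\def\X{{\cal X}}
\def\F{{\cal F}}
\def\Ga{\Gamma}

\title{Descent on rationally connected fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\baselineskip=15pt
\maketitle

\begin{abstract}
\noindent We prove that the Hasse principle for the varieties that arise in
descent on toric fibrations over $\Q$ is equivalent to Colliot-Th\'el\`ene's
conjecture for all families of homogeneous spaces with connected stabilisers
over projective space, over all number fields. For arbitrary rationally
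connected fibres we find a weak form of a conjecture of Harpaz and Wittenberg
that is both necessary and sufficient for the fibration method to work.
\end{abstract}

\section{Introduction}

Let $k$ be a number field. By a {\em fibration} we mean a surjective morphism
$f:X\to\P^1_k$ with rationally connected geometric generic fibre, where $X$ is
smooth, proper and geometrically integral. We say that $f$ has the
{\em fibration property} if the union of the sets $X_t(\AA_k)^\Br$, over all
$t\in\P^1(k)$ with smooth fibre, is dense in $X(\AA_k)^\Br$. If in addition
$X_t(k)$ is dense in $X_t(\AA_k)^\Br$ for all but finitely many $t$, then
$X(k)$ is dense in $X(\AA_k)^\Br$, as Colliot-Th\'el\`ene's conjecture predicts.
Skorobogatov \cite[Thm.~1.1]{Sk} reached this conclusion for families of torsors
of a constant torus, assuming the Hasse principle and weak approximation for
certain varieties $W_\alpha$. We show that these varieties govern a much larger
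class of fibrations, that weak approximation need not be assumed, and that
the varieties defined over $\Q$ suffice for all number fields.

Let $M=\{P_1,\ldots,P_r\}$ be a non-empty set of closed points of $\P^1_k$.
Put $K_i=k(P_i)$, $\deg M=\sum[K_i:k]$ and $U=\P^1_k\setminus M$. Write
$t=\lambda/\mu$. Let $l_i=\lambda-a_i\mu$, where $a_i\in K_i$ is the value of $t$
at $P_i$, or $l_i=\mu$ if $P_i=\infty$. Given finite extensions $k_i/K_i$ and
$\alpha\in\prod K_i^*$, the variety
$W_\alpha\subset\A^2_k\times\prod R_{k_i/k}(\A^1_{k_i})$ is defined by
\begin{equation}
\alpha_i\,l_i(\lambda,\mu)=N_{k_i/K_i}(z_i),\quad i=1,\ldots,r,
\qquad(\lambda,\mu)\neq(0,0). \label{eqW}
\end{equation}
We write $\pi:W_\alpha\to\P^1_k$ for the map $(\lambda:\mu)$. The words
``every $W_\alpha$'' refer to all choices of $M$, $k_i$ and $\alpha$.

In \S2 we define a class of henselian fields of cohomological dimension $1$,
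which we call Ax fields. A fibration satisfies {\em condition} (A) if its
generic fibre has a point in every Ax field containing $k(t)$.
By Proposition \ref{exA} this holds in each of the following cases.
\begin{itemize}
\item The generic fibre is birationally equivalent to a homogeneous space of a
connected linear group over $k(t)$, with any stabilisers.
\item The generic fibre is any rationally connected variety, and the non-split
fibres are reduced divisors with normal crossings. (A fibre is {\em split}
if it has a non-empty geometrically integral open subscheme.)
\end{itemize}

\begin{theo}\label{one}
The following statements are equivalent.

{\rm (a)} Over $\Q$, every $W_\alpha$ satisfies the Hasse principle.

{\rm (b)} For every finite Galois extension $L/\Q$ and every non-zero
$\Phi\in\Q[t]$, the Brauer--Manin obstruction is the only obstruction to the Hasse
principle for smooth proper models of $N_{L/\Q}(z)=\Phi(t)$.

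{\rm (c)} Over every number field, every $W_\alpha$ satisfies the Hasse principle
and weak approximation.

{\rm (d)} Over every number field, every fibration satisfying {\rm (A)} has the
fibration property.

{\rm (e)} Let $X$ be a smooth, proper, geometrically integral variety over any
number field $k$, with a surjective morphism to $\P^n_k$ whose generic fibre is
birationally equivalent to a homogeneous space of a connected linear group with
connected geometric stabilisers. Then $X(k)$ is dense in $X(\AA_k)^\Br$.
\end{theo}

Over a totally imaginary field a given fibration requires only the points used
in \cite{Sk}, and one choice of the fields $k_i$.

\begin{theo}\label{two}
Let $k$ be totally imaginary. Let $f$ be a fibration satisfying {\rm (A)}
whose fibres outside $M$ are split, where $\deg M\geq2$. There is a finite Galois
extension $L'/k$ containing $K_1,\ldots,K_r$ with the following property.
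If the varieties $W_\alpha$ attached to $M$ and $k_1=\ldots=k_r=L'$ satisfy the
Hasse principle and weak approximation, then $f$ has the fibration property.
\end{theo}

The varieties $W_\alpha$ come from the descent theory of Colliot-Th\'el\`ene and
Sansuc, see \cite{CTSk, Sk}. For general fibres the closest earlier result is
due to Harpaz and Wittenberg \cite[Thm.~1.5]{HW}, and was refined in \cite{HWW}.
It assumes a conjecture on locally split values of polynomials
\cite[Conj.~9.1]{HW}, which follows from {\em strong} approximation on open
subsets of the $W_\alpha$ \cite[Cor.~9.10]{HW}; see \cite[\S5]{CWX} for results in
the opposite direction. That conjecture is known over $\Q$ when all $P_i$ are
rational, by the work of Matthiesen \cite{Ma} following \cite{BM}, and in a
number of cases with $\deg M\leq3$, see \cite{BS, HWW}. It is a statement about
integrality at all places at once, whereas (a) and (b) only ask for one rational
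point.

We now drop condition (A). Let $L/k$ be a finite Galois extension containing all
the $K_i$, and let $d_v=d_v(L)$ be the residue degree in $L$ of a finite place
$v$ of $k$. Call $v$ {\em good} for $(M,L)$ if it is unramified in $L$, its
residue field has at least $2\deg M$ elements, the $a_i$ are integral above $v$,
and the points of $M(\bar k)$ have distinct reductions. For such $v$ and
$t=(\lambda:\mu)\in U(k_v)$ with $\min(v(\lambda),v(\mu))=0$, the multiplicity
with which $t$ meets $M$ is
$$n_v(t)=\sum_{i=1}^r v\big(N_{K_i/k}(l_i(\lambda,\mu))\big).$$
Let $S$ be a finite set of places. A family $(t_v)\in\prod_{v\in S}U(k_v)$ is
{\em $L$-admissible} if it lifts to $\prod_{v\in S}W_\alpha(k_v)$, where all
$k_i=L$, for some $\alpha$ such that each $\alpha_i$ is a local norm from $L$
at the places of $K_i$ not above $S$.

For positive integers $N$ and $d$ let $N[d]$ be the largest divisor of $N$ whose
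prime factors all divide $d$. Put $N[d]^+=N[d]$ if $d$ has at most one prime
factor, and $N[d]^+=N$ otherwise.

\medskip

\noindent{\bf Hypothesis} ${\rm D}^+(M)$. {\em For all $L$ and $N$, and every $S$
containing some finite set that depends on $M,L,N$, each $L$-admissible family
$(t_v)_{v\in S}$ can be approximated arbitrarily well by points $t\in U(k)$ such
that $N[d_v]^+$ divides $n_v(t)$ for all $v\notin S$.}

\medskip

Hypothesis ${\rm D}(M)$ is the same statement with $N[d_v]$ in place of
$N[d_v]^+$. For comparison, \cite[Conj.~9.1]{HW} asks, under similar local
assumptions, that $n_v(t)=0$ whenever $d_v>1$. For a separable binary form $H$ of
degree $D$ over $k$ we also consider the hypersurface in $\P^{2D-1}$, depending
on a parameter $\theta$, given by
\begin{equation}
H(x_0,y_0)=\sum_{j=1}^{D-1}\theta^jH(x_j,y_j). \label{eqAx}
\end{equation}

\begin{theo}\label{three}
For any number field $k$ the following are equivalent.

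{\rm (a)} Every fibration over $k$ has the fibration property.

{\rm (b)} The fibration property holds when the generic fibre is a product of Weil
restrictions to $k(t)$ of hypersurfaces {\rm (\ref{eqAx})} over algebras
$k(t)[\theta]/(\theta^n-R)$, where $R\in k(t)^*$.

{\rm (c)} Hypothesis ${\rm D}^+(M)$ holds for every $M\supsetneq\{\infty\}$.
\end{theo}

In particular, Colliot-Th\'el\`ene's conjecture for the explicit varieties in (b)
implies the fibration property for all rationally connected fibres.

The equivalences are unconditional, but the statements that they relate remain
open. Compared with \cite{Sk}, we need larger fields $k_i$ and, in Theorem
\ref{one}, other points $P_i$. We do not know whether (A) can be removed from
Theorem \ref{one}. The remark at the end of \S2 shows that the local statement
behind our proof is false without it.

The local results are in \S2, and the three theorems are proved in \S3.
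The idea is that a norm from a large field has highly divisible valuation at
the places that do not split in a given subfield, and that this divisibility
already forces the fibre to have a local point. The first assertion fails when the
Frobenius is a complex conjugation. A quadratic base change removes these places,
and also makes approximation automatic.

The hypersurfaces (\ref{eqAx}) go back to Ax \cite{Ax}. Our local arguments build
on the work of Koll\'ar \cite{Ko07} and Hogadi and Xu \cite{HX} on degenerations,
and use ultraproducts in the manner of Ax and Kochen, as do \cite{DK, Ka}.
The proof of Proposition \ref{fib} follows \cite{H94} and \cite[\S9]{HW}.
Standard facts about Brauer groups can be found in \cite{CTS}.

\section{Points of varieties over henselian fields}

A field is {\em PAC} if every geometrically integral variety over it has a
rational point. Let $\Pi$ be a set of primes. A {\em $\Pi$-number} is a positive
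integer whose prime factors lie in $\Pi$. An {\em Ax field of type} $\Pi$ is a
henselian valued field $E$ with value group $\Z[1/p:p\in\Pi]$, of transcendence
degree $1$ over a trivially valued subfield $F$ that maps onto the residue field,
where $F$ is a PAC field of characteristic zero with absolute Galois group
$\prod_{p\in\Pi}\Z_p$. The inertia group of $E$ is $\prod_{p\notin\Pi}\Z_p$, so all
Sylow subgroups of its absolute Galois group are of the form $\Z_p$.
Thus $E$ has cohomological dimension $1$, and $\Br(E)=0$.

Let $C$ be a smooth projective curve over $F$ with $F(C)\subset E$. The valuation
is centred at a point $o\in C(F)$; let $\varpi$ be a local parameter at $o$.
For any $\Pi$-number $n$, Hensel's lemma allows us to write $\varpi=c\tau^n$ with
$c\in F^*$ and $\tau\in E$. The henselisation of $F(\tau)$ in $E$ contains $F(C)$.
Hence a smooth $F(C)$-variety with a point in the completion $F((\tau))$ has an
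$E$-point.

Let $\X\to C$ be a dominant morphism from a smooth integral $F$-variety, with
generic fibre $X$. Let $x$ be an $F$-point of $\X_o$ at which the support of $\X_o$
has normal crossings. Grouping the geometric branches into Galois orbits, we
write in the completed local ring at $x$
\begin{equation}
\varpi=\varepsilon\prod_j N_{F_j/F}(y_j)^{m_j}. \label{nc}
\end{equation}
Here $\varepsilon$ is a unit, and $y_j=0$ is a branch with field of definition $F_j$.
The coordinates of the $y_j$ in bases of the $F_j/F$ are part of a regular
system of parameters.

\begin{lem}\label{lift}
Suppose that $\Pi\neq\emptyset$, that $g=\gcd(m_j)$ is a $\Pi$-number, and that
$\varpi/\varepsilon(x)\in E^{*g}$. Then $X(E)\neq\emptyset$.
\end{lem}
{\em Proof.} Multiplying $y_1$ by a root of $\varepsilon/\varepsilon(x)$, we can
assume that $\varepsilon$ is constant. The degrees $[F_j:F]$ are $\Pi$-numbers,
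hence so is $\gcd(m_j[F_j:F])$. Thus some $\Pi$-number $n$ has the form
$\sum b_jm_j[F_j:F]$ with all $b_j>0$. Write $\varpi=c\tau^n$. As $g$ divides $n$,
we have $c/\varepsilon\in F^*\cap E^{*g}=F^{*g}$. Norm maps of finite extensions
of a PAC field are surjective, so $c/\varepsilon=\prod N_{F_j/F}(\eta_j)^{m_j}$ with
$\eta_j\in F_j^*$. Sending $y_j$ to $\eta_j\tau^{b_j}$ and the remaining parameters
to $0$, we obtain an $F[[\tau]]$-point of $\X$ at which $\varpi=c\tau^n$. $\Box$

\medskip

The next lemma is a form of the Lefschetz fixed point theorem, cf.\ \cite{Th}.
The d\'evissage is similar to that in \cite{ELW}.

\begin{lem}\label{fix}
Let $F$ be a PAC field of characteristic zero whose absolute Galois group is a
pro-$p$ group, and let $m$ be prime to $p$. Let $\mu_m$ act on a projective
$F$-scheme $Z$ with $H^0(Z,\O_Z)=F$ and $H^i(Z,\O_Z)=0$ for $i>0$. Then $\mu_m$
fixes an $F$-point of $Z$.
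\end{lem}
{\em Proof.} Put $Y=Z/\mu_m$. The direct image of $\O_Z$ on $Y$ is a $\Z/m$-graded
algebra ${\cal A}$ with ${\cal A}_0=\O_Y$. Equivariant coherent sheaves on $Z$ are
graded coherent ${\cal A}$-modules $\F$. Let $\zeta$ be a primitive complex $m$-th
root of unity, and consider the additive function
$$\Lambda(\F)=\sum_{a\in\Z/m}\chi(Y,\F_a)\,\zeta^a\ \in\ \Z[\zeta]/(p).$$
We have $\Lambda(\O_Z)=1$. So it is enough to show that $\Lambda$ is identically
zero for any projective $\mu_m$-scheme $Z$ without fixed $F$-points.

By noetherian induction we can assume this for all invariant closed subschemes
other than $Z$. Filtering $\F$, we reduce to the case when $Z$ is reduced and $Y$
is integral, with generic point $\eta$. Then $\Lambda$ vanishes on torsion modules,
so $\Lambda(\F)$ depends only on the graded ${\cal A}_\eta$-module $\F_\eta$.

Suppose that ${\cal A}$ has a non-zero local section of degree $a\neq0$. Its $m$-th
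power is a non-zero function on $Y$, so it is invertible at $\eta$. Thus $\F_\eta$
is isomorphic to its shift by $a$, and $(1-\zeta^a)\Lambda(\F)=0$. Since
$1-\zeta^a$ divides $m$, we get $\Lambda(\F)=0$.

Otherwise $Z=Y$ and the action is trivial. Then $Y(F)=\emptyset$, so $Y$ is not
geometrically integral. Its normalisation $\tilde Y$ is therefore a scheme over a
non-trivial finite extension of $F$, and $p$ divides $\chi(\tilde Y,\O_{\tilde Y})$.
At $\eta$ any $\F$ is a sum of shifts of the direct image of $\O_{\tilde Y}$, so
again $\Lambda(\F)=0$. $\Box$

\begin{prop}\label{RC}
Let $E$ be an Ax field of type $\Pi$, where $\Pi$ has at most one element or is the
set of all primes. Then any smooth, proper, rationally connected variety $X$ over
$E$ has an $E$-point.
\end{prop}
When $\Pi$ is the set of all primes this is a case of a theorem of Kartas \cite{Ka}.

\medskip

\noindent{\em Proof.} We can assume that $X$ is projective and is defined over a
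subfield $F(C)$ as above. If $\Pi=\emptyset$, then $F$ is algebraically closed and we
apply \cite{GHS}. Let $\Pi\neq\emptyset$. Choose a smooth projective model $\X\to C$
such that the support of $\X_o$ has strict normal crossings. Write the least
common multiple of the multiplicities of $\X_o$ as $nm$, where $n$ is a $\Pi$-number
and $m$ has no prime factor in $\Pi$. Write $\varpi=c\tau^n$ in $E$.

Let $C'$ be the smooth projective curve with function field $F(C)(s)$, where
$cs^{nm}=\varpi$. It has a single point $o'$ above $o$, and $\mu_m$ acts on $C'$ by
multiplying $s$. Let $\X'$ be an equivariant projective desingularisation of
$\X\times_CC'$. We claim that $Z=\X'_{o'}$ has an $F$-point $x'$ fixed by $\mu_m$.
If $m=1$, we use the theorem that a degeneration of rationally connected varieties
over a smooth curve contains a geometrically integral subvariety
\cite[Thm.~1.2]{HX}. If $m>1$, then $\Pi=\{p\}$. Since $\X'$ and $C'$ are smooth and
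$H^i(X,\O_X)=0$ for $i>0$, the higher direct images of $\O_{\X'}$ on $C'$ vanish
\cite[Thm.~7.1]{Ko86}. By flatness and base change, Lemma \ref{fix} applies to $Z$.

Let $x\in\X(F)$ be the image of $x'$. As the crossings are strict, (\ref{nc}) takes
the form $\varpi=\varepsilon\prod y_j^{m_j}$ in $\O_{\X,x}$. Put $g=\gcd(m_j)$ and
$$u=s^{nm/g}\prod y_j^{-m_j/g}.$$
Then $u^g=\varepsilon/c$, so $u$ is a unit at $x'$, because $\X'$ is normal.
The group $\mu_m$ acts on $u$ with weight $nm/g$ and fixes $x'$. Hence $m$ divides
$nm/g$, that is, $g$ divides $n$. So $g$ is a $\Pi$-number, and
$\varpi/\varepsilon(x)=\tau^nu(x')^{-g}\in E^{*g}$. Now apply Lemma \ref{lift}. $\Box$

\begin{prop}\label{exA}
A fibration satisfies {\rm (A)} if its generic fibre is birationally equivalent to a
homogeneous space of a connected linear group, or if its non-split fibres are
reduced divisors with normal crossings.
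\end{prop}
{\em Proof.} By theorems of Steinberg and Springer \cite[III.2.3, III.2.4]{Se}, such a
homogeneous space over a perfect field of cohomological dimension $1$ has a point.
This settles the first case, by the Lang--Nishimura lemma.

In the second case let $k(t)\subset E$. By Proposition \ref{RC} we can assume
$\Pi\neq\emptyset$. As $F$ is algebraically closed in $E$, it contains $k$. If
$t\in F$, the generic fibre has an $F$-point, since $F$ is PAC. Otherwise take
$C=\P^1_F$ and $\X=X\times_kF$. If $\X_o$ is split, it has a smooth $F$-point. If not,
it is reduced with normal crossings, and has an $F$-point by \cite[Thm.~1.2]{HX}.
In both cases Lemma \ref{lift} applies with $g=1$. $\Box$

\medskip

We now transfer these results to the completions of a number field $k$.

\begin{prop}\label{local}
Let $f:X\to\P^1_k$ be a fibration. Let $X^0\subset f^{-1}(U)$ be an open set that
contains the generic fibre and is smooth over $U$ with geometrically integral fibres.
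Let $B'\subset\Br(X^0)$ be a finite subgroup. There exist $L$ and $N$ such that, for
almost all $v$ and all $t\in U(k_v)$ with $N[d_v]^+\mid n_v(t)$, the fibre $X^0_t$ has
a $k_v$-point at which $B'$ vanishes. If $f$ satisfies {\rm (A)}, the same holds with
$N[d_v]$ in place of $N[d_v]^+$.
\end{prop}
{\em Proof.} Spread out $X^0\to U$ and $B'$ over a ring of $S$-integers. For almost all
$v$, if $n_v(t)=0$, then $X^0_t$ has an integral point by the Lang--Weil estimates and
Hensel's lemma, and $B'$ vanishes at this point.

Suppose that one of the two statements is false. Let $L_1\subset L_2\subset\ldots$ be
finite Galois extensions of $k$ containing the $K_i$, with union $\bar k$. For each $j$
we find a counterexample $(v_j,t_j)$ for $L=L_j$ and $N=j!$, where $v_j$ is good and
has residual characteristic greater than $j$, and $n_{v_j}(t_j)>0$. Let $K$ be the
ultraproduct of the $k_{v_j}$ for a non-principal ultrafilter; ``most $j$'' will refer
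to this ultrafilter. The field $K$ is henselian. Its residue field $F$ is an
$\aleph_1$-saturated PAC field of characteristic zero with Galois group $\hat\Z$,
see \cite[Ch.~7, 20]{FJ}. We lift $F$ to a subfield of the valuation ring. This subfield
is algebraically closed in $K$, so it contains the algebraic closure $F_0$ of $k$ in $K$.

The point $t=(t_j)\in U(K)$ reduces to some $P_i$. Let $\varpi=\Phi_i(t)$, where $\Phi_i$
is the minimal polynomial of $a_i$, or $\varpi=1/t$ if $P_i=\infty$. The valuation of
$\varpi$ is $\gamma=(n_{v_j}(t_j))>0$. In particular, $t$ is transcendental over $k$.

Let $\Pi_0$ be the set of primes dividing the order of the absolute Galois group
$\Ga_{F_0}$, which is a quotient of $\hat\Z$. For fixed $m$ the degree
$[L_mF_0:F_0]=[L_mF:F]$ equals $d_{v_j}(L_m)$ for most $j$. So each prime of $\Pi_0$
divides $d_{v_j}(L_j)$ for most $j$, and $\gamma$ is divisible by every $\Pi_0$-number.
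If we are proving the first statement and $|\Pi_0|\geq2$, then $\gamma$ is divisible by
every positive integer, and we let $\Pi$ be the set of all primes. In all other cases
we put $\Pi=\Pi_0$. We shall construct an Ax field $E$ of type $\Pi$ with
$k(t)\subset E\subset K$.

If $\Pi$ is the set of all primes, put $F_1=F$ and write $\varpi=c_n\tau_n^n$ for each
$n$, with $c_n\in F^*$ and $\tau_n\in K$. Otherwise $\Pi=\Pi_0$, and we choose $F_1$,
$c_n$ and $\tau_n$ as follows.

Take a countable elementary subfield of $F$. It contains $F_0$, is PAC, and has Galois
group $\hat\Z$. Let $F_1$ be its algebraic extension corresponding to
$\prod_{p\in\Pi}\Z_p\subset\hat\Z$. Algebraic extensions of PAC fields are PAC, so $F_1$
is PAC. Since $\prod_{p\in\Pi}\Z_p$ maps onto $\Ga_{F_0}$, the extension $F_1/F_0$ is
regular. Thus every finitely generated $F_0$-subalgebra of $F_1$ has an
$F_0$-homomorphism to $F$. By saturation $F_1$ embeds into $F$ over $F_0$. We fix such an
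embedding.

Next, $F_0^*\to F^*/F^{*n}$ is surjective for every $\Pi$-number $n$. It is enough to
check this when $n$ is a power of $p\in\Pi$. If the $p$-part of $\Ga_{F_0}$ is infinite,
the kernel of $\hat\Z\to\Ga_{F_0}$ has order prime to $p$, so
$H^1(F_0,\mu_n)=H^1(F,\mu_n)$. If it is finite, then $p=2$ and $-1$ is not a square in
$F_0$, by the Artin--Schreier theorem. Then $-1$ generates the group $F^*/F^{*2}$ of order
$2$, whence $F^*=\pm F^{*n}$. Therefore for every $\Pi$-number $n$ we can write
$\varpi=c_n\tau_n^n$ with $c_n\in F_0^*$ and $\tau_n\in K$.

In both cases the $c_n$ lie in a subfield of $F_1$ that is algebraically closed in $K$.
Hence $\tau_{nn'}^{n'}/\tau_n\in F_1$, and the fields $F_1(\tau_n)$ form a directed
system. Their union has residue field $F_1$ and value group $\Z[1/p:p\in\Pi]\gamma$.
Its henselisation $E\subset K$ is an Ax field of type $\Pi$. It contains $t$: this is
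clear if $P_i=\infty$, and otherwise follows from Hensel's lemma for the polynomial
$\Phi_i-\varpi$, because the residue of $t$ is a simple root of $\Phi_i$ in $F_0$.

By Proposition \ref{RC} for the first statement, and by (A) for the second, $X_{k(t)}$
has an $E$-point. The group $B'$ vanishes at this point, as $\Br(E)=0$. Cover $X^0$ by
finitely many affine open sets. Over each of them form the fibred product of
Severi--Brauer schemes representing the elements of $B'$, and let $X^1$ be the disjoint
union of these products. A point of $X^0$ with values in a field lifts to $X^1$ if and
only if $B'$ vanishes at it. Thus $X^1$ has a $K$-point above $t$, and so a
$k_{v_j}$-point above $t_j$ for most $j$. This is a contradiction. $\Box$

\begin{lem}[Ax]\label{ax}
Let $K$ be a field with a discrete valuation $w$. Suppose that $H$ has integral
coefficients and no non-trivial zero in the residue field, and that $w(\theta)$ is
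prime to $D$. Then the hypersurface {\rm (\ref{eqAx})} has no $K$-point.
\end{lem}
{\em Proof.} We have $w(H(x,y))=D\min(w(x),w(y))$. So the non-zero terms of (\ref{eqAx})
have distinct valuations modulo $D$. $\Box$

\medskip

\noindent{\bf Remark}. The last statement of Proposition \ref{local} fails without (A).
Take $k=\Q$, $M=\{0,\infty\}$ and the generic fibre (\ref{eqAx}) with $\theta=t$, where $H$
is the product of forms defining a quadratic field and a cyclic cubic field. For any $L$,
Chebotarev's theorem gives infinitely many primes $p$ that are inert in both fields and
satisfy $5\nmid d_p$. For almost all of them the fibre at $t=p^{N[d_p]}$ has no
$\Q_p$-point, whatever $N$ is.

\section{Descent and the fibration property}

We recall from \cite[Lemma 3.2 and the proof of Prop.~3.3]{Sk} that $W_\alpha$ is smooth
and geometrically integral, that $\pi$ is flat, and that $\pi^{-1}(P_i)$ is integral with
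$k_i$ in its function field. Over $\bar k$ the variety $W_\alpha$ has only constant
invertible functions and trivial Picard group. Hence $\Br_1(W_\alpha)$ consists of constant
classes. So does the Brauer group of a smooth compactification of $W_\alpha$, as this
variety is geometrically rational.

Let $\rho_{i,v}:(K_i\otimes_kk_v)^*\to\Gal(L/K_i)^\ab$ be the reciprocity map. By Artin's
reciprocity law, a family $(t_v)_{v\in S}$ is $L$-admissible if and only if the $t_v$ have
homogeneous coordinates $q_v\in k_v^2$ such that
\begin{equation}
\sum_{v\in S}\rho_{i,v}(l_i(q_v))=0,\qquad i=1,\ldots,r. \label{adm}
\end{equation}

\begin{prop}\label{fib}
Let $f$ be a fibration whose fibres outside $M$ are split. Assume that $k$ is totally
imaginary or that $\infty\in M$. Suppose that ${\rm D}^+(M)$ holds, or that $f$ satisfies
{\rm (A)} and ${\rm D}(M)$ holds. Then $f$ has the fibration property. The hypothesis is
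needed for only one pair $(L,N)$, which depends on $f$ and $M$.
\end{prop}
{\em Proof.} As $X_{k(t)}$ is rationally connected, there is a finite subgroup
$B\subset\Br(X_{k(t)})$ that generates this group modulo the image of $\Br(k(t))$. For each
closed point $P\in U$ choose a geometrically integral component $Y_P\subset X_P$ of
multiplicity $1$. Remove from $f^{-1}(U)$ the other components of the fibres and the points
where $f$ is not smooth, and call the result $X^0$. Let $B_P\subset B$ consist of the
classes whose residue at $Y_P$ comes from $H^1(k(P),\Q/\Z)$. Then $B_P=B$ for almost all
$P$. Put $B_0=\bigcap_PB_P$.

The corestriction $\bigoplus_iH^1(K_i,\Q/\Z)\to H^1(k,\Q/\Z)$ is surjective. This is clear
if $\infty\in M$, and holds for totally imaginary $k$ because $k$ then has strict
cohomological dimension $2$. By Faddeev's exact sequence, for each $\beta\in B_0$ there is
$\gamma_\beta\in\Br(k(t))$ such that $\beta-f^*\gamma_\beta$ is unramified at every $Y_P$.
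These differences generate a finite subgroup $B'\subset\Br(X^0)$. Let $L$ and $N$ be given
by Proposition \ref{local}.

Let $V\subset U$ be a dense open set over which $f$ is smooth, and over which $B$ and the
$\gamma_\beta$ are unramified. We use two results of Harari.

(i) There is a Hilbert subset of $V(k)$ for whose points $t$ the group $B$ generates
$\Br(X_t)$ modulo constants, see \cite[Thm.~2.3.1]{H97} or \cite[Prop.~4.1]{HW}. By
Ekedahl's argument \cite{Ek}, one can force $t$ to be in a Hilbert set by prescribing its
reduction, in an integral model of $V$, at finitely many places as large as we like.
The fibres satisfying these conditions have points at these places, by Lang--Weil.

(ii) If $B_P\neq B$, there are infinitely many places $v$ with a non-empty open set of
$t\in V(k_v)$ such that every element of $\Hom(B/B_P,\Q/\Z)$ has the form
$\beta\mapsto\inv_v\beta(x)$ with $x\in X_t(k_v)$. Indeed, the residues of $B$ define an
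abelian covering of an open subset of $Y_P$ with geometric Galois group
$\Hom(B/B_P,\Q/\Z)$. Take $v$ large and completely split in its field of constants, and let
$t$ meet $P$ with multiplicity $1$ at $v$. By the geometric Chebotarev theorem every element
of this group is the Frobenius of a rational point of the reduction of $Y_P$. This point
lifts to $x\in X_t(k_v)$, and its Frobenius gives the invariants of $B$ at $x$, up to sign
\cite[Cor.~2.4.3]{H94}.

Let $(x_v)\in X(\AA_k)^\Br$, and let $S_0$ be the finite set of places where we wish to
approximate. The variety $X$ is rationally connected \cite{GHS}, so $\Br(X)$ is finite modulo
constants. We can thus assume that $f(x_v)\in V$ for all $v$, and enlarge $S_0$ so that
each element of $\Br(X)$ is constant on $X(k_v)$ for $v\notin S_0$. We also include in $S_0$
the finite sets of places occurring in Proposition \ref{local} and in the hypothesis. The
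points $x_v$ with $v\notin S_0$ can now be changed freely. We change finitely many of them so
that $f(x_v)$ satisfies the conditions in (i), and those in (ii) at one further place $v_P$
for each $P$ with $B_P\neq B$, the $v_P$ being distinct. We arrange that $B$ vanishes at
$x_{v_P}$. Let $S_1$ be the union of $S_0$ and all these places.

The variety $Y=f^{-1}(V)\times_{\P^1_k}(\A^2_k\setminus0)$ is open in a projective line bundle
over $X$, whose Brauer group is $\Br(X)$. Lift $x_v$ to $(x_v,q_v)\in Y(k_v)$. Consider the
finite subgroup of $\Br(Y)$ generated by $B'$ and the classes
${\rm cores}_{K_i/k}(l_i,\chi)$, where $\chi\in\Hom(\Gal(L/K_i),\Q/\Z)$. Harari's formal lemma
\cite[Cor.~2.6.1]{H94} gives a finite set $S\supset S_1$ and new points
$(x_v,q_v)\in Y(k_v)$ for $v\in S\setminus S_1$ such that, for each class in this subgroup,
the sum of its invariants over $S$ is zero. In particular (\ref{adm}) holds, so
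$(f(x_v))_{v\in S}$ is $L$-admissible.

Let $t\in V(k)$ be a close approximation to this family given by the hypothesis. For
$v\in S$ choose $x'_v\in X_t(k_v)$ close to $x_v$, by the implicit function theorem. For
$v\notin S$ choose $x'_v\in X_t(k_v)$ at which $B'$ vanishes, by Proposition \ref{local}.
Then $(x'_v)$ is orthogonal to $B'$. It is also orthogonal to $B_0$, because
$\gamma_\beta(t)\in\Br(k)$. So the homomorphism $\beta\mapsto\sum_v\inv_v\beta(x'_v)$ on $B$
is a sum of elements $\phi_P\in\Hom(B/B_P,\Q/\Z)$. Using (ii), replace $x'_{v_P}$, at which
$B$ vanishes, by a point at which the invariants of $B$ are given by $-\phi_P$. The new adelic
point is orthogonal to $B$, hence to $\Br(X_t)$ by (i). It is close to $(x_v)$ at the places
of $S_0$. $\Box$

\medskip

The next two lemmas let us pass to a larger field.

\begin{lem}\label{extend}
Let $L\subset L'$ be finite Galois extensions of $k$, where only $L'$ is assumed to contain
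the $K_i$. Let $q_v$ be coordinates of points $t_v\in U(k_v)$, $v\in S$. Suppose that, for
each $i$, the sum in {\rm (\ref{adm})} formed for $L'$ has trivial image in
$\Gal(LK_i/K_i)^\ab$. Then $(t_v)$ extends to an $L'$-admissible family indexed by a set
$S'\supset S$ such that the places of $S'\setminus S$ split completely in $L$.
\end{lem}
{\em Proof.} The opposite of the $i$-th sum is the class of some
$\sigma_i\in\Gal(L'/LK_i)$. Choose distinct places $v_i\notin S$, good for $(M,L')$, such that
$\sigma_i$ is the Frobenius of a place of $L'$ above $v_i$. Then $v_i$ splits in $L$, and the
induced place $w_i$ of $K_i$ has degree $1$. Choose a primitive integral vector $q_{v_i}$ with
$w_i(l_i(q_{v_i}))=1$. All other valuations of the $l_j(q_{v_i})$ above $v_i$ are zero. So $v_i$
contributes $\sigma_i$ to the $i$-th sum and nothing to the others. $\Box$

\begin{lem}\label{order}
Let $L/k$ be finite Galois, and let $N\geq1$. There is a finite Galois extension $L'/k$
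containing $L$ with the following property. If the restriction of
$\sigma\in\Ga_k=\Gal(\bar k/k)$ to $L$ has order $d$ and is not the restriction of a complex
conjugation, then the order of $\sigma|_{L'}$ is divisible by $N[d]$.
\end{lem}
{\em Proof.} By Artin--Schreier theory, the non-trivial torsion elements of $\Ga_k$ are the
complex conjugations, and each of them generates its own centraliser. So for $\sigma$ as in the
statement the closed subgroup generated by $\sigma$ is torsion-free. Its $p$-part is then
$\Z_p$ for every $p\mid d$. Hence some $L'$ works for $\sigma$, and so for a neighbourhood of
$\sigma$. The set of these $\sigma$ is compact, and we take the compositum of finitely many
fields. $\Box$

\medskip

\noindent{\em Proof of Theorem} \ref{two}. Let $(L,N)$ be the pair from Proposition \ref{fib},
and put $h=(\deg M)!$. Let $L'$ be given by Lemma \ref{order} for $L$ and $hN$. There are no
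complex conjugations, so $(hN)[d_v]$ divides $d_v(L')$ for all $v$ unramified in $L'$. We
check ${\rm D}(M)$ for $(L,N)$, assuming that the places outside $S$ are good for $(M,L')$.

Extend the given family by Lemma \ref{extend} to an $L'$-admissible family on $S'$, and let
$W_\alpha$ be a corresponding variety. For $v\notin S'$ there is $q_v$ such that all $l_i(q_v)$
are units above $v$, so $W_\alpha(k_v)\neq\emptyset$. By assumption $W_\alpha$ has a $k$-point
such that $t=(\lambda:\mu)$ is close to $t_v$ for $v\in S'$.

For $v\in S'\setminus S$ we have $d_v=1$, and there is nothing to check. Let $v\notin S'$ and
$n_v(t)>0$. Each $l_i(\lambda,\mu)$ is a local norm from $L'$ at each place $w$ of $K_i$ above
$v$, so $d_v(L')$ divides $h\,w(l_i(\lambda,\mu))$. Put $e=\min(v(\lambda),v(\mu))$. We have
$w(l_i(\lambda,\mu))=e+n_v(t)$ for one pair $(i,w)$, with $w$ of degree $1$. For all other pairs
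this valuation is $e$, and such pairs exist because $\deg M\geq2$. Hence $(hN)[d_v]$ divides
$h\,n_v(t)$, so $N[d_v]$ divides $n_v(t)$. $\Box$

\medskip

From now on $k$ is any number field and $M\supsetneq\{\infty\}$. Let $\Phi\in k[t]$ be the
monic separable polynomial defining $M\cap\A^1_k$, and let $h=\deg\Phi$. For good $v$ and
$t\in U(k_v)$ we have
\begin{equation}
v(\Phi(t))=n_v(t)\qquad\text{or}\qquad v(\Phi(t))=-h\,n_v(t), \label{val}
\end{equation}
according as $t$ is integral or not. Fix $L$ and $N$. Let $S$ be a finite set of places such
that all $v\notin S$ are good for $(M,L)$ and prime to $hN$. Let $(t_v)_{v\in S}$ be
$L$-admissible, and let $\Omega_v\subset U(k_v)$ be an open neighbourhood of $t_v$.

\begin{prop}\label{base}
There exist a morphism $g:\P^1_k\to\P^1_k$ of degree $2$ such that $M'=g^{-1}(M)$ has no
$k$-point, a finite Galois extension $L'/k$ containing $L$, a variety $W'$ of the form
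{\rm (\ref{eqW})} attached to $M'$ with all fields $k_i$ equal to $L'$, and points
$w_v\in W'(k_v)$ for all $v$, such that the following holds. Put $U'=\P^1_k\setminus M'$ and
$s_v=\pi(w_v)$.

{\rm (1)} All $s_v$ lie in $U'$. For $v\in S$ we have $g(s_v)\in\Omega_v$, and even
$g(\P^1(k_v))\subset\Omega_v$ if $v$ is not complex.

{\rm (2)} For some $c\in k^*$ the function $R=c\,\Phi\circ g$ is a norm from $L'$ of an
invertible function on $\pi^{-1}(U')\times_kL'$.

{\rm (3)} We have $n_v(g(s_v))=0$ for all $v\notin S$, except for finitely many places with
$d_v(L)=1$.

{\rm (4)} If $v\notin S$ and $n_v(g(s))>0$ for some $s\in U'(k_v)$, then $(hN)[d_v(L)]$
divides $d_v(L')$.
\end{prop}
{\em Proof.} Let $q_v=(\lambda_v,\mu_v)$ satisfy (\ref{adm}). For $v\in S$ choose a binary
quadratic form $\psi_v$ over $k_v$ with $\psi_v(1,0)=1$, anisotropic if $v$ is not complex.
Choose distinct places $v_0,\ldots,v_r\notin S$ that split in $L$, and embeddings
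$L\subset k_{v_i}$. The linearly independent pairs $(A,B)$ of binary quadratic forms make up the
complement of a closed subset of codimension $2$ in $\A^6$. Such a variety satisfies strong
approximation off $v_0$ \cite[Lemma 1.8]{HW}. So we can find $A,B\in k[x,y]$ such that
\begin{itemize}
\item $(A,B)$ is very close to $(\lambda_v\psi_v,\mu_v\psi_v)$ for $v\in S$;
\item $A$ and $B$ are integral and linearly independent modulo $v$ for $v\notin S\cup\{v_0\}$;
\item $Q_i=l_i(A,B)$ is irreducible modulo $v_i$, for $i=1,\ldots,r$.
\end{itemize}
Then $Q_i$ is irreducible over $L$, and $A$ and $B$ are coprime. Put $g=(A:B)$. If $v\in S$ is
not complex, then $g(\P^1(k_v))\subset\Omega_v$, as $\psi_v$ is anisotropic and $\P^1(k_v)$ is
compact. In particular, no complex conjugation fixes a point of $M'(\bar k)$. There is one point
of $M'$ above $P_i$. Its residue field $K_i'$ is quadratic over $K_i$ and is not contained in $L$.
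If $l'_i$ is the associated linear form, then $Q_i=b_iN_{K_i'/K_i}(l_i')$ with $b_i\in K_i^*$.

Let $L_1$ be the Galois closure over $k$ of $LK_1'\cdots K_r'$. Let $L_2$ be given by Lemma
\ref{order} for $L_1$ and $hN$. Choose a finite set $S_2\supset S\cup\{v_0\}$ outside which all
places are good for $(M',L_2)$, and the $b_i$ and the resultant of $A$ and $B$ are units. Let $L'$
be obtained from $L_2$ by adjoining the $(hN)^j$-th roots of unity, where $j$ is so large that
$hN$ divides $d_v(L')$ for all $v\in S_2\setminus S$. The extension $L'/k$ is still unramified
outside $S_2$.

Property (4) is clear for $v\in S_2\setminus S$. If $v\notin S_2$ and $n_v(g(s))>0$, then $s$ meets
$M'$ at $v$. So the Frobenius at $v$ in $\Gal(L_1/k)$ fixes a point of $M'(\bar k)$ and is not a
complex conjugation. Now (4) follows from the choice of $L_2$.

We next choose vectors $q'_v\in k_v^2$. For $v\in S\cup\{v_0\}$ put $q'_v=(1,0)$. For any other $v$
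the form $\prod N_{K_i/k}(Q_i)$, of degree $2\deg M$, is non-zero modulo $v$. As $v$ is good for
$(M,L)$, there is an integral $q'_v$ such that all $Q_i(q'_v)$ are units above $v$. Consider the
$i$-th sum (\ref{adm}) for $M'$, $L'$ and $(q'_v)_{v\in S_2}$. Reciprocity maps are compatible with
norms, so its image in $\Gal(LK_i'/K_i')^\ab=\Gal(L/K_i)^\ab$ is
$$\sum_{v\in S_2}\rho_{i,v}(Q_i(q'_v))-\sum_{v\in S_2}\rho_{i,v}(b_i).$$
The second sum is zero by the reciprocity law. In the first sum the terms with $v\in S$ add up to
zero by (\ref{adm}), since $Q_i(1,0)$ is close to $l_i(q_v)$. The term at $v_0$ vanishes because $v_0$
splits in $L$. The other terms are symbols of units at unramified places, so they vanish too.

By Lemma \ref{extend}, after changing $q'_v$ at finitely many places outside $S_2$ that split in $L$,
we obtain an $L'$-admissible family indexed by some $S'\supset S_2$. Let $W'$ be a variety with points
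$w_v$ above the $q'_v$ for $v\in S'$, whose coefficients $\alpha_i$ are local norms outside $S'$. For
$v\notin S'$ the $l_i'(q'_v)$ are units, so there is a point $w_v$ above $q'_v$ as well. This gives
(1) and (3).

Finally, on $W'$ each $N_{K_i/k}(Q_i)$ is a constant multiple of $N_{L'/k}(z_i)$. The form $B$ is the
$Q_i$ with $P_i=\infty$, and $\Phi\circ g=B^{-h}\prod_{P_i\neq\infty}N_{K_i/k}(Q_i)$. This gives (2).
$\Box$

\medskip

\noindent{\em Proof of Theorem} \ref{one}. Write (d$_k$) and (e$_k$) for statements (d) and (e) over a
fixed field $k$. We first show that (c) implies (d$_k$) for every $k$, and that each of (a) and (b)
implies (d$_\Q$). By Proposition \ref{fib} it is enough to prove ${\rm D}(M)$ for all
$M\supsetneq\{\infty\}$. We use the notation of Proposition \ref{base}.

We claim that there is $s\in\P^1(k)=U'(k)$, close to $s_v$ at the complex places, such that $R(s)$ is a
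local norm from $L'$ everywhere. Under (c), or under (a) when $k=\Q$, we take the image of a suitable
$k$-point of $W'$ and use (2). Now assume (b) and $k=\Q$. Let $Z$ be a smooth proper model of
$N_{L'/\Q}(z)=R(s)$ on which $s$ is a morphism. Rescaling $z$ by the denominator of $R$ shows that (b)
applies to $Z$. By (2) there is a morphism $\pi^{-1}(U')\to Z$, if $Z$ is chosen to contain the part of
this hypersurface above $U'$. It pulls $\Br(Z)$ back to unramified, hence constant, classes. So the
image of $(w_v)$ lies in $Z(\AA_\Q)^\Br$, and $Z$ has a rational point, say above $s$. Then
$R(s)\in\Q^*$ is a limit of local norms at every place, so it is a local norm. This proves the claim.

Put $t=g(s)$. By (1) we have $t\in\Omega_v$ for all $v\in S$. Let $v\notin S$ be such that
$d_v=d_v(L)>1$ and $n_v(t)>0$. Both $R(s)$ and $R(s_v)$ are local norms, so their valuations are
divisible by $d_v(L')$. By (3) we have $v(R(s_v))=v(c)$. Hence $d_v(L')$ divides $v(\Phi(t))$.
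By (4) and (\ref{val}), $(hN)[d_v]$ divides $h\,n_v(t)$, so $N[d_v]$ divides $n_v(t)$. This proves
${\rm D}(M)$.

Next, (d$_k$) implies (e$_k$), by induction on $n$. The case $n=0$ is Borovoi's theorem \cite{Bo}.
Let $n\geq1$. The density of $X(k)$ in $X(\AA_k)^\Br$ is a birational invariant of smooth, proper,
rationally connected varieties, so we can replace $\P^n_k$ by $\P^1_k\times\P^{n-1}_k$. The projection
$X\to\P^1_k$ is a fibration, by \cite{GHS}. Its generic fibre is birationally equivalent to a smooth
family of homogeneous spaces over a dense open subset of $\P^{n-1}_{k(t)}$. This family has a point in
every Ax field containing $k(t)$, as in Proposition \ref{exA}, so (A) holds. The induction hypothesis
applies to all but finitely many fibres over $\P^1(k)$, and (d$_k$) gives the result.

Clearly (e$_\Q$) implies (b). It also implies (c). Indeed, for $W_\alpha$ defined over $k$, the generic
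fibre of $R_{k/\Q}(W_\alpha)\to R_{k/\Q}(\A^2_k)$ is a torsor of a torus. Geometrically,
$R_{k/\Q}(W_\alpha)$ is a product of smooth rational varieties with only constant invertible functions
and trivial Picard groups, so it has the same properties. Thus the Brauer group of its smooth
compactification is constant. By (e$_\Q$) it satisfies the Hasse principle and weak approximation over
$\Q$, which means that $W_\alpha$ satisfies them over $k$.

We have shown that each of (a) and (b) implies (c), that
(c)$\,\Rightarrow\,$(d)$\,\Rightarrow\,$(e)$\,\Rightarrow\,$(b), and it is obvious that (c) implies (a).
$\Box$

\medskip

\noindent{\em Proof of Theorem} \ref{three}. Proposition \ref{fib} shows that (c) implies (a), and (b) is
a special case of (a). Assume (b). We prove ${\rm D}^+(M)$ in the notation of Proposition \ref{base}.
We can assume that $N>1$. Put $G=\Gal(L'/k)$, and let $G_p$ be a Sylow $p$-subgroup of $G$.

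Let $\ell$ be a prime factor of $hN$, and let $n_\ell$ be the largest power of $\ell$ dividing $hN$. The
greatest common divisor of the indices $[G:G_p]$, for all primes $p\neq\ell$, is a power of $\ell$. Hence
some disjoint union of $G$-sets $G/G_p$ with $p\neq\ell$ has cardinality $D_\ell$, a power of $\ell$
greater than $n_\ell$. Let $H_\ell$ be a separable binary form of degree $D_\ell$ over $k$ whose zeros form
this $G$-set. An element of $G$ whose order is divisible by $\ell$, or by two distinct primes, fixes no
zero of $H_\ell$.

Equation (\ref{eqAx}) with $H=H_\ell$ defines a smooth family over $\G_m$. Take its Weil restriction along
the finite \'etale map $\theta\mapsto\tau=\theta^{n_\ell}$, and let $T\to\G_m$ be the fibred product of these
Weil restrictions over all $\ell\mid hN$. The geometric fibres of $T$ are products of smooth Fano
hypersurfaces of dimension at least $3$. They are rationally connected, have trivial Brauer group, and
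their Picard groups are freely generated by the hyperplane classes. Over $L'$ the forms $H_\ell$ have
zeros, so $T$ has a section. Put $e=\prod D_\ell$. If $\tau$ is an $e$-th power in a field, then $T_\tau$ has
a point in this field: take $x_0=\tau^{1/D_\ell}$, $x_{n_\ell}=1$ and all other coordinates equal to $0$.

Choose a finite set $\Sigma\supset S$ such that for $v\notin\Sigma$ the following holds: $v$ is unramified in
$L'$; both $c$ and $R(s_v)$ are units; the $H_\ell$ are integral and separable modulo $v$; and
$T_\tau(k_v)\neq\emptyset$ for every unit $\tau$. This is possible by (3) and Lang--Weil. By (2) we can write
$R(s_v)=N_{L'/k}(\xi_v)$ with $\xi_v\in(L'\otimes_kk_v)^*$. Dirichlet's theorem for ray classes gives
$\xi\in L'^*$ such that $\xi\xi_v$ is an $e$-th power for $v\in\Sigma$, and $\xi$ is a unit outside $\Sigma$
except at one place of degree $1$. The place $v_*$ of $k$ below it splits in $L'$. Put
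$R_1=N_{L'/k}(\xi)R$. Let $Z\to\P^1_k$ be a fibration whose restriction to $U'$ is the pullback of $T$ by
$R_1:U'\to\G_m$. By construction there is a point $x_v\in Z(k_v)$ above $s_v$ for every $v$.

We claim that $(x_v)\in Z(\AA_k)^\Br$. The geometric generic fibre of $Z$ has trivial Brauer group, and its
Picard group is a permutation module. So any $\beta\in\Br(Z)$ comes from a class $\gamma$ in the Brauer group
of the function field of $\P^1_k$. This class is unramified on $U'$, where the fibres are geometrically
integral. Its residues at $M'$ are killed by $L'$, since there is a section over $L'$. Hence $\pi^*\gamma$ is
unramified on $W'$. It is algebraic by Tsen's theorem, so it is constant. Therefore
$\sum_v\inv_v\beta(x_v)=\sum_v\inv_v(\pi^*\gamma)(w_v)=0$.

By (b) there is $s\in U'(k)$, close to $s_v$ for $v\in\Sigma$, such that $Z_s$ has points everywhere locally.
Put $t=g(s)$ and $\tau=R_1(s)$. Then $t\in\Omega_v$ for $v\in S$. Let $v\notin S$ be such that $d_v=d_v(L)>1$
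and $n_v(t)>0$. By (3) we have $v\notin\Sigma\cup\{v_*\}$, so $v(\tau)=v(\Phi(t))$. In view of (\ref{val}), it
remains to show that $n_\ell$ divides $v(\tau)$ for each prime $\ell$ dividing $N[d_v]^+$.

Suppose instead that $v(\tau)=\ell^bm$, where $\ell\nmid m$ and $\ell^b<n_\ell$. Every unit of $k_v$ has an
$\ell^b$-th root in an unramified extension of degree dividing $\ell^b$: either all units are $\ell$-th powers,
or $k_v$ contains the $\ell$-th roots of unity and we can extract $\ell$-th roots one at a time. So $\tau$ has
an $\ell^b$-th root, of valuation $m$, in such an extension. After a further totally ramified extension we
obtain a field $K$, of residue degree $j\mid\ell^b$ over $k_v$, containing an element $\theta$ of normalised
valuation $m$ with $\theta^{n_\ell}=\tau$. As $T_\tau(k_v)\neq\emptyset$, the hypersurface (\ref{eqAx}) for
$H_\ell$ and this $\theta$ has a $K$-point.

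Let $\sigma\in G$ be a Frobenius at $v$. If $\ell\mid d_v$, then $n_\ell$ divides the order of $\sigma$ by (4),
so $\ell$ divides the order of $\sigma^j$. If $\ell\nmid d_v$, then $d_v$ has two prime factors, and both divide
the order of $\sigma^j$. In either case $H_\ell$ has no non-trivial zero in the residue field of $K$. This
contradicts Lemma \ref{ax}. $\Box$

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax. A field of cohomological dimension 1 which is not $C_1$.
{\em Bull. Amer. Math. Soc.} {\bf 71} (1965) 717.

\bibitem{Bo} M. Borovoi. The Brauer--Manin obstructions for homogeneous spaces with connected or
abelian stabilizer. {\em J. reine angew. Math.} {\bf 473} (1996) 181--194.

\bibitem{BM} T.D. Browning and L. Matthiesen. Norm forms for arbitrary number fields as products of
linear polynomials. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 50} (2017).

\bibitem{BS} T.D. Browning and D. Schindler. Strong approximation and a conjecture of Harpaz and
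Wittenberg. arXiv:1509.07744.

\bibitem{CWX} Y. Cao, D. Wei and F. Xu. Strong approximation for a family of norm varieties.
arXiv:1803.11003.

\bibitem{CTSk} J.-L. Colliot-Th\'el\`ene and A.N. Skorobogatov. Descent on fibrations over $\P^1_k$
revisited. {\em Math. Proc. Camb. Phil. Soc.} {\bf 128} (2000) 383--393.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and A.N. Skorobogatov. {\em The Brauer--Grothendieck group.}
Springer, 2021.

\bibitem{DK} B. Duesler and A. Knecht. Rationally connected varieties over the maximally unramified
extension of $p$-adic fields. arXiv:0906.2364.

\bibitem{Ek} T. Ekedahl. An effective version of Hilbert's irreducibility theorem.
{\em S\'eminaire de th\'eorie des nombres, Paris 1988--1989}, Birkh\"auser, 1990, 241--249.

\bibitem{ELW} H. Esnault, M. Levine and O. Wittenberg. Index of varieties over Henselian fields and
Euler characteristics of coherent sheaves. {\em J. Algebraic Geom.} {\bf 24} (2015) 693--718.

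\bibitem{FJ} M. Fried and M. Jarden. {\em Field arithmetic.} 3rd ed., Springer, 2008.

\bibitem{GHS} T. Graber, J. Harris and J. Starr. Families of rationally connected varieties.
{\em J. Amer. Math. Soc.} {\bf 16} (2003) 57--67.

\bibitem{H94} D. Harari. M\'ethode des fibrations et obstruction de Manin.
{\em Duke Math. J.} {\bf 75} (1994) 221--260.

\bibitem{H97} D. Harari. Fl\`eches de sp\'ecialisations en cohomologie \'etale et applications
arithm\'etiques. {\em Bull. Soc. Math. France} {\bf 125} (1997) 143--166.

\bibitem{HWW} Y. Harpaz, D. Wei and O. Wittenberg. Rational points on fibrations with few non-split
fibres. {\em J. reine angew. Math.} {\bf 791} (2022) 89--133.

\bibitem{HW} Y. Harpaz and O. Wittenberg. On the fibration method for zero-cycles and rational points.
{\em Ann. of Math.} {\bf 183} (2016) 229--295.

\bibitem{HX} A. Hogadi and C. Xu. Degenerations of rationally connected varieties.
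{\em Trans. Amer. Math. Soc.} {\bf 361} (2009) 3931--3949.

\bibitem{Ka} K. Kartas. On geometrically $C_1$ fields. arXiv:2407.19986.

\bibitem{Ko86} J. Koll\'ar. Higher direct images of dualizing sheaves I.
{\em Ann. of Math.} {\bf 123} (1986) 11--42.

\bibitem{Ko07} J. Koll\'ar. A conjecture of Ax and degenerations of Fano varieties.
{\em Israel J. Math.} {\bf 162} (2007) 235--251.

\bibitem{Ma} L. Matthiesen. On the square-free representation function of a norm form and
nilsequences. {\em J. Inst. Math. Jussieu} {\bf 17} (2018) 107--135.

\bibitem{Se} J.-P. Serre. {\em Galois cohomology.} Springer, 1997.

\bibitem{Sk} A.N. Skorobogatov. Descent on toric fibrations. arXiv:1312.7539.

\bibitem{Th} R.W. Thomason. Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique.
{\em Duke Math. J.} {\bf 68} (1992) 447--462.

\end{thebibliography}

\end{document}
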